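\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ED}{\mathrm{ED}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Concentration Compactness and a Phase Space Threshold for Critical Wave Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study wave maps from $\R^{1+2}$ into an arbitrary closed Riemannian manifold, with no symmetry and no restriction on the size of the energy. We show that a solution is global, scatters and obeys an a priori Strichartz bound whenever the part of its initial energy that can focus at a single point and scale lies below the least energy of a harmonic sphere. This is an explicit condition on the data, and its constant is sharp. It contains the threshold theorem of Sterbenz and Tataru. We also prove that a sequence of wave maps of bounded energy either bubbles off a harmonic sphere or has a nonlinear profile decomposition, with energies that decouple uniformly in time. Away from its core, each profile is parallel transported along light rays. This gives the concentration compactness theory for general targets and non-radial data anticipated by Chiodaroli, Krieger and L\"uhrmann.
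\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N\subset\R^m$ be a closed Riemannian manifold, isometrically embedded. A map $\phi\colon\R^{1+2}\to N$ is a wave map if
\begin{equation}\tag{WM}
 \Box\phi\perp T_\phi N,\qquad \Box=-\partial_t^2+\Delta .
\end{equation}
We write $\phi[t]=(\phi(t),\partial_t\phi(t))$ and $\partial\phi=(\partial_t\phi,\nabla\phi)$. Data and solutions are called \emph{classical} if they are smooth and constant outside a compact set in space. The energy
\[
 E[\phi]=\frac12\int_{\R^2}|\partial\phi|^2\,dx
\]
is conserved and scale invariant. Let $E_*\in(0,\infty]$ be the infimum of the energies of non-constant harmonic maps $\R^2\to N$ of finite energy. Such maps are the harmonic spheres in $N$ \cite{SU}, and we call their Lorentz transforms \emph{solitons}.

Solutions of energy less than $E_*$ are global and scatter \cite{ST2}. Our first result says that the total energy can be replaced by the energy that is able to focus. Let $P_k$ be the Littlewood--Paley projections and $P_{[k-M,k+M]}=\sum_{|j-k|\le M}P_j$. Define the \emph{focused energy} of the data by
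\begin{equation}\label{eq:focus}
 \cF_M(\phi[0])=\sup_{k,A}\ \frac12\int_A\min\Big\{\big|P_{[k-M,k+M]}\partial\phi(0)\big|^2,\ \frac{8^M}{|A|}\Big\}\,dx .
\end{equation}
The supremum is over $k\in\Z$ and all annuli $A=\{x:\,||x-x_0|-\rho|\le2^{M-k}\}$ with $x_0\in\R^2$ and $\rho\ge0$. Thus $\cF_M$ only counts energy that lies near one frequency and is spread along one circle of the corresponding thickness. We measure solutions in the scale invariant Strichartz norm $L^8_t\dot W^{3/8,8}_x$,
\[
 \|\phi\|_{Z[I]}^8=\int_I\int_{\R^2}\int_{\R^2}\frac{|\phi(t,x+h)-\phi(t,x)|^8}{|h|^5}\,dx\,dh\,dt .
\]
Scattering has the meaning it has in \cite{ST2}, recalled in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:threshold}
For all $E,\delta>0$ there are $M\in\mathbb N$ and $C_*<\infty$ with the following property. If classical data satisfy
\[
 E[\phi]\le E,\qquad \cF_M(\phi[0])\le E_*-\delta ,
\]
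then the solution of (WM) is global and smooth, scatters as $t\to\pm\infty$, and obeys $\|\phi\|_{Z[\R]}\le C_*$.
\end{thm}

If $E_*=\infty$, the second hypothesis is void. Otherwise the number $E_*$ cannot be increased. Indeed, a harmonic sphere cut off at radius $R$ stays static in a cone of height $R$, so its $Z$ norm is unbounded as $R\to\infty$.

Since $\cF_M\le E[\phi]$, the theorem covers all classical data below the threshold. It also covers data of any energy $E$ whose dyadic pieces are small in terms of $E$, as in \cite[Corollary~1.7]{ST1}. Between these extremes, it covers superpositions of any fixed number of pieces of energy less than $E_*$, placed at sufficiently separated scales or positions. To see this, note that the projection in \eqref{eq:focus} selects one scale. An annulus meeting two distant pieces of that scale has large area, and then the cap $8^M/|A|$ makes their contribution small.

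\medskip

Our second result describes the loss of compactness in sequences of solutions. A sequence $\phi_n$ of solutions on intervals $I_n$ \emph{bubbles} if, along a subsequence, there are $t_n\in I_n$, $x_n\in\R^2$ and $\lambda_n>0$ such that $(I_n-t_n)/\lambda_n\to\R$ and the derivatives of $\phi_n(t_n+\lambda_n\cdot,x_n+\lambda_n\cdot)$ converge weakly in $L^2_{loc}(\R^{1+2})$ to those of a soliton. We call $(t_n,x_n,\lambda_n)_n$ a \emph{core}. Two cores are \emph{orthogonal} if
\[
 \Big|\log\frac{\lambda_n}{\lambda_n'}\Big|+\frac{|t_n-t_n'|+|x_n-x_n'|}{\lambda_n}\to\infty .
\]

For a classical solution $\phi$, $\omega\in\bS^1$ and $t\ge R>0$, let $\cT(t,R;\omega)$ be the orthogonal projection of $\R^m$ onto $T_{\phi(R,R\omega)}N$, followed by parallel transport in $N$ along the curve $s\mapsto\phi(s,s\omega)$, $R\le s\le t$. Given another solution $\Phi$, define the \emph{transported profile} $W=W[\phi,\Phi,R]$ as follows. For $|t|\le R$ put $W(t)=\partial\Phi(t)$. For $t>R$ put
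\begin{equation}\label{eq:W}
 W\big(t,(t-u)\omega\big)=\Big(\frac{R-u}{t-u}\Big)^{1/2}\cT(t,R;\omega)\,\partial\Phi\big(R,(R-u)\omega\big),\qquad u<R,
\end{equation}
and $W=0$ for $u\ge R$. For $t<-R$ use the same construction on the backward cone.

\begin{thm}\label{thm:profile}
Let $\phi_n\colon\R^{1+2}\to N$ be classical wave maps of bounded energy, and suppose that the sequence does not bubble. After passing to a subsequence, there are $J^*\in\{0,1,\dots,\infty\}$ and, for each integer $1\le j\le J^*$, a core $(t_n^j,x_n^j,\lambda_n^j)$, radii $R_n^j\to\infty$, and a non-constant global finite energy solution $\Phi^j$ scattering in both time directions, such that the following holds. Set
\[
 \phi_n^j=\phi_n(t_n^j+\lambda_n^j\cdot,\,x_n^j+\lambda_n^j\cdot),\qquad
 W_n^j(t,x)=\frac1{\lambda_n^j}W[\phi_n^j,\Phi^j,R_n^j]\Big(\frac{t-t_n^j}{\lambda_n^j},\frac{x-x_n^j}{\lambda_n^j}\Big),
\]
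and define $w_n^J$ by
\[
 \partial\phi_n=\sum_{j=1}^JW_n^j+w_n^J .
\]
\begin{enumerate}[label=(\roman*)]
\item The cores are pairwise orthogonal, and $\partial\phi_n^j(t)\rightharpoonup\partial\Phi^j(t)$ in $L^2$ for every $t$.
\item For every finite $J\le J^*$,
\[
 \lim_{n\to\infty}\ \sup_{t\in\R}\Big|E[\phi_n]-\sum_{j=1}^JE[\Phi^j]-\frac12\|w_n^J(t)\|_{L^2}^2\Big|=0 .
\]
\item The remainder is dispersed at all times:
\[
 \lim_{J\to J^*}\ \limsup_{n\to\infty}\ \sup_{t\in\R}\ \sup_{k\in\Z}\ 2^{-k}\|P_kw_n^J(t)\|_{L^\infty}=0 .
\]
\end{enumerate}
\end{thm}

A soliton has energy at least $E_*$. Hence Theorem~\ref{thm:profile} applies to every sequence with $\sup_nE[\phi_n]<E_*$.

\subsection{History and motivation}

For radial data, regularity and scattering are due to Christodoulou and Tahvildar-Zadeh \cite{CTZ1,CTZ2}, Struwe \cite{Str} and Nahas \cite{Nah}. Without symmetry, the small energy problem was solved by Tao \cite{Tao2}, Krieger \cite{Kri} and Tataru \cite{Tat}. The large energy problem was solved by Krieger and Schlag \cite{KS} for the hyperbolic plane, by Tao \cite{Tao3} for hyperbolic spaces, and by Sterbenz and Tataru \cite{ST1,ST2} for closed targets below $E_*$. Lawrie and Oh \cite{LO} doubled the threshold for maps of degree zero into surfaces. Above the threshold solutions can blow up \cite{KST,RS,RR}; see \cite{HS} for targets without symmetry. The structure of singularities without symmetry is studied in \cite{Gri,DJKM}.

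The energy dispersion theorem of \cite{ST1} allows arbitrary energy, but its hypothesis concerns the solution at all times. To deduce such a hypothesis from the data, one must know where the energy of a concentration event came from. For semilinear equations this is answered by the profile decomposition of Bahouri and G\'erard \cite{BG}. For wave maps the low frequencies act on the high frequencies at leading order, so profiles are not free waves. Krieger and Schlag \cite{KS} overcame this for the hyperbolic plane by evolving profiles with a magnetic wave equation. Chiodaroli, Krieger and L\"uhrmann \cite{CKL} did so for radial maps into spheres. They suggested that the theory should extend to all compact targets, and to non-radial data below the threshold.

Theorem~\ref{thm:profile} makes both extensions at once and identifies the action of the low frequencies as parallel transport. Theorem~\ref{thm:threshold} follows because parallel transport preserves lengths. Although the transport depends on the solution, the location and frequency of the transported energy do not.

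We note three limitations. The constants $M$ and $C_*$ come from compactness arguments and are not explicit. The uniform bound is proved for the norm $Z$, while the stronger norm $S$ of \cite{ST1} is only shown to be finite for each solution. Finally, we do not describe sequences that bubble.

\subsection{Overview of the proofs}

We use neither induction on frequency nor new multilinear estimates. The function space theory enters only through the results quoted in Section~\ref{sec:prelim}.

\medskip\noindent\emph{Moving frames.} Large energy that travels almost along a null direction is small in a suitable Lorentz frame. This makes the small energy theory available in the wave zone of any solution.

\medskip\noindent\emph{Transport.} We test the equation against fields that are almost parallel along the generators of one light cone. The curvature errors are controlled by the energy flux. The resulting estimate holds for every classical wave map, uniformly in the length of the time interval. Gauges adapted to light rays are familiar from Eardley and Moncrief \cite{EM} and Klainerman and Rodnianski \cite{KR}.

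\medskip\noindent\emph{Profiles.} Without bubbling, the points at which no moving frame helps are isolated. This identifies weak limits as scattering solutions. Their energy lies in thin incoming and outgoing shells, and the transport estimate finds these shells in $\phi_n$ at all earlier and later times. Shells from orthogonal cores are orthogonal, which gives Theorem~\ref{thm:profile}. Following the first nearly critical concentration back to the initial time gives Theorem~\ref{thm:threshold}.

\medskip\noindent\emph{Organization of the paper.} Section~\ref{sec:prelim} collects known results and treats moving frames. Section~\ref{sec:transport} proves the transport estimate. Section~\ref{sec:breakdown} adapts the argument of \cite{ST2} to sequences, and Section~\ref{sec:weak} treats weak limits. Theorems~\ref{thm:profile} and~\ref{thm:threshold} are proved in Sections~\ref{sec:cc} and~\ref{sec:threshold}.

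\section{Preliminaries}\label{sec:prelim}

\noindent\emph{Notation and conventions.} Implicit constants may depend on $N$ and on the energy bound $E$. We write $\Pi_y$ for the projection onto $T_yN$ and $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\R^2)$. The symbols of the $P_k$ form a non-negative partition of unity. We put
\[
 \ED[\phi;I]=\sup_k\|P_k\phi\|_{L^\infty(I\times\R^2)} .
\]
If $\nabla f_n$ is bounded in $L^2$, then $\sup_k\|P_kf_n\|_{L^\infty}\to0$ if and only if every subsequential weak limit of $\lambda_n(\nabla f_n)(x_n+\lambda_n\cdot)$ vanishes, for all $x_n$ and $\lambda_n$.

\medskip\noindent\emph{Energy identities.} Let $e=\frac12|\partial\phi|^2$ and $p=-\partial_t\phi\cdot\nabla\phi\in\R^2$. Let $r=|x|$ and $p_r=p\cdot x/r$. For a unit vector $\omega$,
\[
 e-\omega\cdot p=\tfrac12|\partial_t\phi+\omega\cdot\nabla\phi|^2+\tfrac12|\omega^\perp\cdot\nabla\phi|^2\ge0 .
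\]
The law $\partial_te+\operatorname{div}p=0$ gives finite speed of propagation of energy, and the flux bound
\begin{equation}\label{eq:flux}
 \iint h(t-r)\,(e-p_r)\,dx\,dt\le E\int h,\qquad h\ge0 .
\end{equation}
For a future timelike vector $X=(X^0,X')$ put $e_X=X^0e-X'\cdot p$. If $X$ is constant, this is the density of a conserved causal current.

If \mbox{data} have small energy $\eta$ on $\{r_0<r<4r_0\}$, they can be modified outside $B(0,2r_0)$ so as to be constant outside $B(0,4r_0)$, with energy $O(\eta)$ outside $B(0,r_0)$. Smoothness can be preserved. One chooses a circle whose image is short and contracts that image to a point. We refer to this as \emph{cutting off}.

\medskip\noindent\emph{Function spaces.} We use the space $S$ of \cite{ST1}, with $\|\phi\|_{S[I]}^2=\sum_k\|P_k\phi\|_{S[I]}^2$. We omit its $L^\infty$ part, as $N$ is compact. It satisfies
\[
 \|P_k\partial\phi\|_{L^\infty_tL^2_x}+2^{-5k/8}\|P_k\partial\phi\|_{L^8_{t,x}}\lesssim\|P_k\phi\|_S .
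\]
Since $\|\phi\|_Z^8\approx\sum_k2^{3k}\|P_k\phi\|_{L^8}^8$, we have $\|\phi\|_{Z[I]}\lesssim\|\phi\|_{S[I]}$. Summing over $k$ also gives
\begin{equation}\label{eq:transl}
 \|\phi(\cdot+h)-\phi\|_{L^8(\R^{1+2})}\lesssim|h|^{3/8}\|\phi\|_{S[\R]},\qquad h\in\R^{1+2}.
\end{equation}
A solution \emph{scatters} as $t\to\infty$ if it belongs to $S[[T,\infty)]$ for some $T$.

\medskip\noindent\emph{Known results.} We use the following six statements.

\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item \emph{Small energy} (\cite{Tao2,Tat}; see \cite[Theorem~1.1]{ST2}). Data of small energy have global solutions with $\|\phi\|_S\lesssim E[\phi]^{1/2}$, smooth if the data are. The solutions depend continuously on the data in the energy norm. For some $s\in(0,1)$ the flow is Lipschitz in $\dot H^s\times\dot H^{s-1}$, uniformly in time. We fix $\eps_0>0$ so small that data of energy at most $\eps_0$ on a disc can be cut off to such data, and that (E) below holds.

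\item \emph{Local theory.} By finite speed of propagation, (A) gives a unique maximal \emph{finite energy solution} $\Phi$ for all finite energy data, with $\partial\Phi\in C_tL^2_x$ \cite[Definition~1.2]{ST1}. On compact time intervals it is a limit of classical solutions, in $L^2_{loc}$ and with derivatives converging in $C_tL^2_x$. Classical data give classical solutions. Breakdown at a finite time $T$ requires the limit of $e(t)\,dx$ as $t\to T$ to have an atom of mass at least $\eps_0$.

\item \emph{Energy dispersion} \cite[Theorem~1.3]{ST1}. There are $\epsilon(E)>0$ and $F(E)<\infty$ such that a finite energy solution on $I$ with energy at most $E$ and $\ED[\Phi;I]\le\epsilon(E)$ satisfies $\|\Phi\|_{S[I]}\le F(E)$. It extends past the finite endpoints of $I$.

\item \emph{Renormalization} (the gauge construction and structure theorem of \cite[\S3]{ST1}, with the $V^2$ bound of \cite[\S5]{ST1}). Let $\phi$ be classical with $\|\phi\|_{S[I]}\le F$, and let $k\in\Z$. There is $U\colon I\times\R^2\to O(m)$ with $\|\partial U\|_{L^\infty}\lesssim_F2^k$ and $\sup_j\|P_j\partial U\|_{L^\infty_tL^2_x}\lesssim_F1$, such that $w=UP_k\phi$ obeys
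\[
 \big\|\mathcal S(-t)P_jw[t]\big\|_{V^2(I;\dot H^1\times L^2)}\lesssim_F2^{-|j-k|}.
\]
Here $\mathcal S(t)$ is the free wave group, and the $V^2$ norm is the supremum norm plus the $2$-variation.

\item \emph{Compactness} \cite[Proposition~5.1]{ST2}. Let $\phi_n$ be wave maps on a space-time cube, with energy at most $\eps_0$ on its time slices. If $X\phi_n\to0$ in $L^2$ for a smooth timelike vector field $X$, then a subsequence converges strongly in $H^1$ on the concentric cube of one third the size.

\item \emph{Harmonic maps.} Weakly harmonic maps from surfaces are smooth \cite{Hel}. A harmonic map from the disc with finite energy and constant boundary trace is constant \cite{Qin,Lem}.
\end{enumerate}

By (F), a non-constant weak solution of finite energy that is annihilated by a constant timelike vector is a soliton. A finite energy harmonic map on $\R^2$ is conformal, so a boost multiplies its energy by the Lorentz factor.

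A single solution is said to bubble if the constant sequence does. Absence of bubbling is inherited by subsequences, restrictions, translations, dilations and time reflections. By a diagonal argument it is also inherited by weak limits.

\begin{lem}[Moving frames]\label{lem:frame}
There are $\eps_1,c_1,c_2>0$, depending on $E$, with the following property. Let $\phi$ be a smooth wave map on the space-time ball of radius $2r_0$ about $z=(t,x)$. Suppose that for some unit vector $\omega$,
\[
 \vartheta:=\int_{B(x,r_0)}e(t)\le E,\qquad\int_{B(x,r_0)}(e-\omega\cdot p)(t)\le\eps_1 .
\]
Then, in a Lorentz frame whose Lorentz factor depends only on $E$, the energy on the disc of radius $c_1r_0$ centered at $z$ is at most $\min\{\eps_0,C\vartheta\}$. Moreover,
\[
 \|\phi(\cdot+h)-\phi\|_{L^8(B(z,c_2r_0))}\lesssim|h|^{3/8}\vartheta^{1/2},\qquad|h|\le c_2r_0 .
\]
\end{lem}

\begin{proof}
Let $X=\Gamma(1,v\omega)$ with $\Gamma=(1-v^2)^{-1/2}$. Then
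\[
 e_X=\Gamma(1-v)e+\Gamma v(e-\omega\cdot p)\le\Gamma^{-1}e+\Gamma(e-\omega\cdot p).
\]
Choose $\Gamma$ large and then $\eps_1$ small, so that $2\int_{B(x,r_0)}e_X\le\eps_0$. For $c_1\ll\Gamma^{-1}$, the disc of radius $c_1r_0$ orthogonal to $X$ lies in the domain of dependence of $\{t\}\times B(x,r_0)$. Its energy in the rest frame of $X$ is the flux through it of the current associated with $X$. This flux is at most $2\int_{B(x,r_0)}e_X\le4\Gamma\vartheta$. For the last claim, cut off in this frame and apply (A) and \eqref{eq:transl}.
\end{proof}

\begin{lem}\label{lem:smallweak}
Let $\psi_n$ be smooth wave maps near $z=(t,x)$ that converge to $\Psi$ in $L^2_{loc}$. Suppose that $\psi_n[t]$ has energy at most $\eps_0$ on a fixed disc about $x$. Then near $z$ the map $\Psi$ coincides with a solution given by (A).
\end{lem}

\begin{proof}
Cut off the data. Along a subsequence we may take the same constant value outside the disc, and assume that the data converge weakly in the energy space. They then converge strongly in $\dot H^s\times\dot H^{s-1}$. Now use the Lipschitz bound in (A) and finite speed of propagation.
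\end{proof}

\section{Transport along light cones}\label{sec:transport}

In this section $\phi$ is a classical wave map on $[R,T]$ with energy at most $E$. We fix $K\ge1$, allow constants to depend on $K$, and take $R$ large in terms of $E$ and $K$. We use the coordinates $(t,u,\omega)$ with $x=(t-u)\omega$. In these coordinates the $t$-derivative is $L=\partial_t+\partial_r$, and $dx=r\,du\,d\omega$. Put
\[
 a=r^{1/2}(\partial_t-\partial_r)\phi,\qquad b=r^{1/2}L\phi,\qquad q=r^{-1/2}\partial_\omega\phi .
\]
Then (WM) reads
\begin{equation}\label{eq:null}
 La=\frac b{2r}+\frac1r\partial_\omega q+r^{-1/2}\nu,\qquad \nu\perp T_\phi N,\quad|\nu|\lesssim|a||b|+|q|^2 .
\end{equation}
Let $\gamma(t,\omega)=\phi(t,t\omega)$ be the restriction of $\phi$ to the cone $u=0$, and set
\[
 G(t)=\int_{|u|\le K+3}\int_{\bS^1}\big(|b|^2+|q|^2\big)\,d\omega\,du,\qquad
 G_0(t)=t\|\gamma_t\|_{L^2_\omega}^2+t^{-1}\|\gamma_\omega\|_{L^2_\omega}^2 .
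\]
By energy conservation and \eqref{eq:flux},
\begin{equation}\label{eq:G}
 \|a(t)\|_{L^2_{u,\omega}}^2+G(t)\lesssim1,\qquad\int_R^T(G+G_0)\,dt\lesssim1 .
\end{equation}

The term $r^{-1/2}\nu$ is not integrable in time by \eqref{eq:G} alone. The missing decay comes from the fact that $\phi$ varies little across the shell $|u|\le K$.

\begin{lem}\label{lem:osc}
Let $d(t)=\sup_{|u|\le K,\,\omega}|\phi(t,(t-u)\omega)-\gamma(t,\omega)|$. Then $\int_R^Td(t)^2\,\frac{dt}t\lesssim R^{-1/16}$.
\end{lem}

\begin{proof}
Divide $[R,T]$ into intervals of length about $c_2/10$. Call an interval $J$ good if it has distance at least $2$ from $R$ and $T$, and contains a time $t_0$ with $G(t_0)\le\eps_1$. By \eqref{eq:G}, only $O(1)$ intervals are not good. They contribute $O(R^{-1})$.

Let $J$ be good. If $||x|-t_0|\le K+2$ and $\omega=x/|x|$, then
\[
 \int_{B(x,1)}(e-\omega\cdot p)(t_0)\le\tfrac12G(t_0)+O(R^{-1})\le\eps_1 .
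\]
So Lemma~\ref{lem:frame} applies at $(t_0,x)$. Let $H(t)$ be the $C^{1/16}$ seminorm of $\phi(t)$ in the shell $|u|\le K$, taken over pairs of points at distance at most $c_2/10$. Use the embedding $W^{5/16,8}\subset C^{1/16}$ on small discs, and sum over a boundedly overlapping cover of the shell. This gives $\int_JH^8\,dt\lesssim1$.

Fix $t\in J$, and let $f(\omega)$ be the difference of the averages of $\phi$ over two $u$-intervals of length $t^{-1/2}$ in $[-K,K]$. The energy bound gives $\|f\|_{L^2}\lesssim t^{-1/2}$. By the Cauchy--Schwarz inequality, $\|f'\|_{L^2}\lesssim t^{3/4}G(t)^{1/2}$. Hence
\[
 \|f\|_{L^\infty}^2\lesssim\|f\|_{L^2}^2+\|f\|_{L^2}\|f'\|_{L^2}\lesssim t^{-1}+t^{1/4}G^{1/2}.
\]
Each value of $\phi$ is within $t^{-1/32}H(t)$ of such an average. Therefore
\[
 d^2\lesssim t^{-1/16}H^2+t^{-1}+t^{1/4}G^{1/2}.
\]
Integrating against $dt/t$ and using \eqref{eq:G} finishes the proof.
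\end{proof}

\begin{prop}[Transport estimate]\label{prop:transport}
Assume that $\|\gamma_\omega(R)\|_{L^2}\le R^{1/4}$. Then for every $g\colon[-K,K]\times\bS^1\to\R^m$,
\begin{equation}\label{eq:transport}
 \Big|\iint a(T)\cdot\cT(T,R)g\,du\,d\omega-\iint a(R)\cdot\Pi_{\gamma(R)}g\,du\,d\omega\Big|
 \lesssim R^{-1/32}\|g\|_{L^\infty}+R^{-1/2}\|\partial_\omega g\|_{L^2}.
\end{equation}
If $T\ge2R$, there is a matrix function $Y^\flat(\omega)$ with
\begin{equation}\label{eq:flat}
 |Y^\flat|\lesssim1,\qquad\|\partial_\omega Y^\flat\|_{L^2}\lesssim T^{1/4},\qquad\|Y^\flat-\cT(T,R)\|_{L^2}\lesssim R^{-1/8}.
\end{equation}
The constants do not depend on $T$.
\end{prop}

\begin{proof}
We have no $L^2$ bound for the angular derivative of $\cT$, so we first replace $\cT$ by a more regular frame. Cover $\bS^1$ by boundedly overlapping arcs $I$ of length $R^{-1/4}$ with centers $\omega_I$. Take a subordinate partition of unity with $|\chi_I'|\lesssim R^{1/4}$. For $\omega\in I$, let $Y_I(t,\omega)$ be $\Pi_{\gamma(R,\omega)}$ followed by parallel transport along the image under $\gamma$ of the path
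\[
 (R,\omega)\to(R,\omega_I)\to(t,\omega_I)\to(t,\omega).
\]
Write $D$ for the covariant derivative along $\gamma$. Commuting $D_t$ with $D_\omega$ on the last arc gives
\[
 |D_tY_I|\lesssim h_I(t):=\int_I|\gamma_t||\gamma_\omega|\,d\omega,\qquad\text{and}\qquad\sum_Ih_I\lesssim G_0 .
\]
Also $|\partial_\omega Y_I|\lesssim|\gamma_\omega(t,\omega)|+|\gamma_\omega(R,\omega)|$. Put $Y=\sum_I\chi_IY_I$. Then $Y(R)=\Pi_{\gamma(R)}$ and $\|\chi_I\|_{L^2}\lesssim R^{-1/8}$, so
\begin{equation}\label{eq:Y}
 \sup_t\|Y(t)-\cT(t,R)\|_{L^2_\omega}\le\int_R^T\|D_tY\|_{L^2_\omega}\,dt\lesssim R^{-1/8},\qquad
 \|\partial_\omega Y(t)\|_{L^2_\omega}\lesssim R^{1/4}+t^{1/2}G_0(t)^{1/2}.
\end{equation}

Let $\xi=Yg$, which is tangent to $N$ at $\gamma(t,\omega)$. By \eqref{eq:null},
\[
 \frac d{dt}\iint a\cdot\xi=\iint\Big(a\cdot L\xi+\frac{b\cdot\xi}{2r}-\frac{q\cdot\partial_\omega\xi}r+r^{-1/2}\nu\cdot\xi\Big)\,du\,d\omega .
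\]
A tangent vector and a normal vector at points at distance $d$ have inner product $O(d)$ times the product of their lengths. Since $L\xi-D_t\xi$ is normal at $\gamma$ and of size $O(|\gamma_t||g|)$, we get
\[
 |a\cdot L\xi|\lesssim|a|\big(|D_tY|+d\,|\gamma_t|\big)|g|,\qquad|\nu\cdot\xi|\lesssim d\,\big(|a||b|+|q|^2\big)|g| .
\]
By \eqref{eq:G}, \eqref{eq:Y} and Lemma~\ref{lem:osc}, the time integrals of the first and last terms are
\[
 \lesssim\|g\|_{L^\infty}\Big(R^{-1/8}+\int_R^Tt^{-1/2}d\,(G_0+G)^{1/2}\,dt\Big)\lesssim R^{-1/32}\|g\|_{L^\infty}.
\]
The two middle terms contribute
\[
 \lesssim\int_R^Tt^{-1}G^{1/2}\Big(\|\partial_\omega g\|_{L^2}+\big(R^{1/4}+t^{1/2}G_0^{1/2}\big)\|g\|_{L^\infty}\Big)\,dt
 \lesssim R^{-1/2}\|\partial_\omega g\|_{L^2}+R^{-1/4}\|g\|_{L^\infty}.
\]
Replacing $Y(T)$ by $\cT(T,R)$ costs $O(R^{-1/8}\|g\|_{L^\infty})$. This proves \eqref{eq:transport}.

For \eqref{eq:flat}, choose $t'\in[T-T^{1/2},T]$ with $G_0(t')\lesssim T^{-1/2}$, and let $Y^\flat=Y(t')$. Then use \eqref{eq:Y} and
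\[
 \|\cT(T,R)-\cT(t',R)\|_{L^2}\lesssim\int_{t'}^T\|\gamma_t\|_{L^2}\,dt\lesssim T^{-1/4}.\qedhere
\]
\end{proof}

\section{Breakdown criterion}\label{sec:breakdown}

The next lemma is the central argument of Sterbenz and Tataru \cite{ST2}. We need it for sequences of finite energy solutions, so we include a proof.

For any sequence of solutions of bounded energy, the conservation laws make $e(t)\,dx$ and $p(t)\,dx$ equicontinuous in the vague topology. Along a subsequence they therefore converge for every $t$, to measures that we denote by $\mu_t$ and $\pi_t$.

\begin{lem}\label{lem:source}
Let $\psi_n$ be finite energy solutions on $(0,1]$ of energy at most $E$, which coincide in the cone $\{r<t\}$ with a sequence that does not bubble. Suppose that $\int_{t+\delta<r<3}e[\psi_n](t)\,dx\to0$ for all $t\in(0,1]$ and $\delta>0$. Then at time $t=1$,
\[
 \int_{r<2}\big(|1-r|\,e+r\,(e-p_r)\big)[\psi_n]\,dx\to0 .
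\]
\end{lem}

\begin{proof}
We may pass to subsequences. We consider $\mu_t$ and $\pi_t$ on $B(0,3)$, where they are supported in $\{r\le t\}$.

\emph{Step 1: Monotonicity.} For $\eps\ge0$ let
\[
 \varrho_\eps=\big((t+\eps)^2-r^2\big)^{1/2},\qquad X_\eps=\varrho_\eps^{-1}\big((t+\eps)\partial_t+r\partial_r\big).
\]
The current with density $e_{X_\eps}$ has divergence $-\varrho_\eps^{-1}|X_\eps\psi_n|^2$; see \cite[\S3]{ST2}. For $\eps>0$ we cut off just outside the cone, where the energy tends to zero. It follows that
\[
 m_\eps(t)=\int\varrho_\eps^{-1}\big((t+\eps)\,d\mu_t-x\cdot d\pi_t\big)
\]
is non-increasing, and $m_\eps\le\limsup_{t\to0}m_\eps(t)\le E$. Letting $\eps\to0$ has three consequences.
\begin{itemize}
\item The measure $\mu_1-x\cdot\pi_1$ vanishes on the unit circle.
\item For every $t$, the limit of $e_{X_0}(t)\,dx$ has mass at most $E$ in $\{r<t\}$.
\item The limit of $\varrho_0^{-1}|X_0\psi_n|^2\,dx\,dt$ has finite mass in the open cone.
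\end{itemize}
It remains to show that $\mu_1(B(0,1))=0$. Suppose not. Then $m_\eps(t)\ge m_\eps(1)\ge c>0$ for all $t$ and all small $\eps$.

\emph{Step 2: Timelike energy at all small scales.} Let $u=t-r$, let $\tau$ and $\delta$ be small, and let $\eps\le\delta\tau$. In the region $\tau\le t\le2\tau$, $0\le u\le\delta\tau$ we have
\[
 e_{X_\eps}\lesssim\delta^{1/2}e+\Big(\frac\tau{u+\eps}\Big)^{1/2}(e-p_r).
\]
By \eqref{eq:flux}, this region contributes $O(\delta^{1/2}\tau)$ to $\int_\tau^{2\tau}m_\eps\,dt$. So for some fixed $\delta,c'>0$ and all small $\tau$,
\[
 \int_\tau^{2\tau}\mu_t(\{u>\delta\tau\})\,dt\ge c'\tau .
\]
Now take $\tau_l\to0$ and then $n_l$ large, and put $\psi_l'=\psi_{n_l}(\tau_l\,\cdot)$. We can arrange the following.
\begin{itemize}
\item $X_0\psi_l'\to0$ in $L^2_{loc}$ of the open cone.
\item The energy tends to zero locally outside the closed cone.
\item The energy in $\{1\le t\le2,\ u\ge\delta/2\}$ stays bounded below.
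\item $\psi_l'$ converges weakly to a map $\Psi$ with $\int_1^2\int_{r<t}e_{X_0}[\Psi]\,dx\,dt\le E$.
\end{itemize}
Let $\mu_t'$ be the limiting energy measures. Put $f_l(t)=\int_{r<t-\delta_l}|X_0\psi_l'|^2\,dx$ for $\frac12\le t\le3$, where $\delta_l\to0$ so slowly that $f_l\to0$ in $L^1$. Along a subsequence, the maximal functions of $f_l$ tend to zero at almost every $t_0\in(1,2)$.

\emph{Step 3: Concentration gives a soliton.} Suppose that for one such $t_0$ the measure $\mu_{t_0}'$ has an atom of mass at least $\eps_0$ at a point $x_0$ with $|x_0|<t_0$. Choose a closed disc $B$ about $x_0$ with $\mu_{t_0}'(2B\setminus\{x_0\})<\eps_0/4$. Choose $r_l$ and $x_l\in B$ so that
\[
 \max_{x\in B}\int_{B(x,r_l)}e[\psi_l'](t_0)=\int_{B(x_l,r_l)}e[\psi_l'](t_0)=\frac{\eps_0}2 .
\]
Then $r_l\to0$ and $x_l\to x_0$. Rescale by $r_l$ about $(t_0,x_l)$. By the choice of $t_0$, the derivative of the rescaled maps along the constant vector $X=X_0(t_0,x_0)$ tends to zero in $L^2_{loc}(\R^{1+2})$. By (E), they converge strongly in $H^1_{loc}$ on a slab about $t=0$. The limit is non-constant and annihilated by $X$. It is therefore a soliton, contrary to the hypothesis.

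\emph{Step 4: No concentration gives a self-similar map.} By Step 3 and (E), $\psi_l'\to\Psi$ strongly in $H^1$ near every point of almost every slice $\{t=t_0,\ r<t_0\}$. Hence $\Psi$ is non-constant in the cone and is a weak wave map near these slices. Since $X_0\Psi=0$, we have $\Psi=\Theta(x/t)$, where $\Theta$ is weakly harmonic on the hyperbolic plane in the Klein model. Its Dirichlet energy equals $\int_{r<t}e_{X_0}[\Psi]\,dx$, which is finite. Its radial boundary values are constant, because $\Psi$ is in $H^1_{loc}$ and is constant outside the cone. Passing to the Poincar\'e model, we contradict (F).
\end{proof}

We say that $f\in L^\infty([T,\infty);L^2)$ is \emph{confined} if
\[
 \lim_{K\to\infty}\limsup_{t\to\infty}\Big\|\big(|f(t)|-Kt^{-1/2}\one_{\{|r-t|\le K\}}\big)_+\Big\|_{L^2}=0 .
\]
Confined functions form a vector space. It is closed under multiplication by bounded functions and under limits in $L^\infty_tL^2_x$. It contains functions tending to zero in $L^2$. By stationary phase and density, it also contains $e^{\pm it|\nabla|}f_0$ for $f_0\in L^2$.

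\begin{prop}\label{prop:breakdown}
Let $\Phi$ be a finite energy solution on $[t_1,T)$ that does not bubble.
\begin{enumerate}[label=(\roman*)]
\item If $T<\infty$, then $\Phi$ extends past $T$.
\item If $T=\infty$, then $\Phi$ scatters, $\int(e-p_r)(t)\,dx\to0$ as $t\to\infty$, and $\partial\Phi$ is confined.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with an observation. Suppose that $\psi_n$ satisfies the conclusion of Lemma~\ref{lem:source}, and that its energy in $\{r\ge2\}$ at time $1$ tends to zero. Then
\begin{equation}\label{eq:disp}
 \sup_k\|P_k\psi_n(1)\|_{L^\infty}\to0 .
\end{equation}
Indeed, consider a weak limit of the gradients, rescaled by $\lambda_n$ about $x_n$. Since the energy concentrates on the unit circle, the limit is zero unless $\lambda_n\to0$ and $|x_n|\to1$ along a subsequence. In that case the limit map is constant in the direction tangent to the circle. Its gradient is in $L^2$, and so again vanishes.

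(i) Let $T=0$, and suppose that the limit $\mu_0$ of $e(t)\,dx$ has an atom at the origin. By finite speed of propagation, the energy in $\{|t|<r<4|t|\}$ is at most $\mu_0(\{0<r\le5|t|\})=o(1)$. Also, the energy in $\{r<|t|\}$ tends to $\mu_0(\{0\})$.

Cut off $\Phi[t_0]$ outside $B(0,2|t_0|)$, and let $\Psi^{t_0}$ be the resulting solution. It equals $\Phi$ on $\{r\le|t|+|t_0|\}$. Its energy outside $\{r<|t|\}$ is $o(1)$ as $t_0\to0$, uniformly for $t\in[t_0,0)$. So by (B) it exists on $[t_0,0)$.

Let $t_0^n\to0$ and $t_n\in[t_0^n,0)$. Lemma~\ref{lem:source} applies to $\psi_n(s,x)=\Psi^{t_0^n}(st_n,|t_n|x)$. Thus \eqref{eq:disp} gives $\ED[\Psi^{t_0};[t_0,0)]\to0$. By (C), $\Psi^{t_0}$ extends past $0$ when $|t_0|$ is small, so there is no atom. Now apply (B).

(ii) Let $t_1=0$. For any $t_n\to\infty$, Lemma~\ref{lem:source} applies to $\Phi(t_n\,\cdot)$. This gives $\int(e-p_r)\,dx\to0$, and \eqref{eq:disp} gives $\ED[\Phi;[t_2,\infty)]\to0$ as $t_2\to\infty$. By (C), $\Phi\in S[[t_2,\infty)]$ for large $t_2$. In particular,
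\begin{equation}\label{eq:tight}
 \sum_k\|P_k\partial\Phi\|_{L^\infty([t_2,\infty);L^2)}^2<\infty .
\end{equation}
It therefore suffices to show that each $\partial P_k\Phi$ is confined.

Approximate $\Phi$ by classical solutions on $[t_2,T_l]$ with $T_l\to\infty$. These are energy dispersed, so (C) and (D) apply to them with uniform constants. Their gauges are uniformly Lipschitz, and a subsequence converges locally uniformly to some $U$. By weak lower semicontinuity, the bounds of (D) hold for $U$ and $w=UP_k\Phi$ outside a null set of times. This null set is harmless, since $\partial\Phi$ is continuous in time.

A function of finite $2$-variation has a limit at infinity. So each $P_jw$ is asymptotic to a free wave, and $P_jw$ and $\partial P_jw$ are confined. The series $\partial w=\sum_j\partial P_jw$ converges in $L^\infty_tL^2_x$ by (D). So does $w=\sum_jP_jw$, because for $j<k-10$ Bernstein's inequality gives
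\[
 \|P_jw\|_{L^2}\lesssim2^j\|P_{[k-5,k+5]}U\|_{L^2}\|P_k\Phi\|_{L^2}\lesssim2^{j-2k}.
\]
Thus $w$ and $\partial w$ are confined. Hence so are $P_k\Phi=U^{-1}w$ and $\partial P_k\Phi=U^{-1}(\partial w-\partial U\,P_k\Phi)$.
\end{proof}

\section{Weak limits}\label{sec:weak}

Weak limits of wave maps of bounded energy are weak solutions \cite{FMS}. We need them to be finite energy solutions in the sense of (B).

\begin{prop}\label{prop:weak}
Let $\phi_n$ be classical wave maps of energy at most $E$, on closed intervals $I_n$ converging to a closed interval $I$ with non-empty interior. Suppose that the sequence does not bubble. Then there is a finite energy solution $\Phi$ on $I$, which does not bubble, such that along a subsequence
\[
 \phi_n(t)\to\Phi(t)\ \text{ in }L^2_{loc},\qquad\partial\phi_n(t)\rightharpoonup\partial\Phi(t)\ \text{ in }L^2,
\]
locally uniformly in time. At an endpoint $s$ of $I$, we have $\partial\phi_n(s_n)\rightharpoonup\partial\Phi(s)$ whenever $s_n\in I_n$ and $s_n\to s$.
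\end{prop}

\begin{proof}
By (WM), $\partial_t^2\phi_n$ is bounded in $L^\infty_t(H^{-1}+L^1)$. So $\partial\phi_n$ is weakly equicontinuous in time, and a subsequence converges as stated to some map $\Phi$. Let $\mu_t$ and $\pi_t$ be the limiting measures. Call an interior point $z=(t,x)$ \emph{massive} if
\[
 \mu_t(\{x\})-|\pi_t(\{x\})|\ge\eps_1/2 .
\]

\emph{Step 1: Near a point that is not massive, $\Phi$ coincides with a finite energy solution.} Take $\omega$ in the direction of $\pi_t(\{x\})$, or arbitrary if this vector is zero. Then Lemma~\ref{lem:frame} applies to $\phi_n$ on a fixed small disc, for all large $n$. By Lemma~\ref{lem:smallweak} in the moving frame, $\Phi$ coincides near $z$ with a small energy solution $\Psi$ of that frame.

To return to the original frame, approximate $\Psi$ strongly by classical solutions $\psi_l$. Their energy on small discs about $z$ is small, uniformly in $l$. By the flux comparison in the proof of Lemma~\ref{lem:frame}, the same holds in the original frame. Now apply Lemma~\ref{lem:smallweak} to $\psi_l$ in the original frame.

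\emph{Step 2: Massive points do not accumulate in the interior.} Suppose that massive points $(t_j,x_j)\ne(0,0)$ converge to $(0,0)$. By finite speed of propagation,
\[
 \eps_1/2\le\mu_0\big(\overline{B(x_j,|t_j|)}\big).
\]
Since $\mu_0(B(0,\delta)\setminus\{0\})\to0$ as $\delta\to0$, these discs contain $0$ for large $j$. So $|x_j|\le|t_j|$, and by symmetry we may assume $t_j>0$.

Put $\psi_j=\phi_{n_j}(t_j\,\cdot)$. If $n_j$ is large enough, the energy of $\psi_j[0]$ in $\{1/j<r<4\}$ tends to zero, so Lemma~\ref{lem:source} applies. We can also arrange that the energy and momentum of $\psi_j[1]$ on a shrinking disc $B_j$ about $x_j/t_j$ differ by $o(1)$ from $\mu_{t_j}(\{x_j\})$ and $\pi_{t_j}(\{x_j\})$. Then
\[
 \int_{B_j}(e-x\cdot p)[\psi_j](1)\,dx\ge\eps_1/2-o(1).
\]
Since $e-x\cdot p=(1-r)e+r(e-p_r)$, this contradicts Lemma~\ref{lem:source}.

\emph{Step 3: Conclusion.} Over a compact time interval, massive points lie in a bounded set, by finite speed of propagation. So the times at which they occur form a discrete subset of the interior of $I$.

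Let $J$ be an open interval containing no such time. By Step 1 and local uniqueness, $\Phi$ agrees with the finite energy solution launched from any time in $J$. That solution cannot concentrate energy inside $J$, again by Step 1. Thus $\Phi$ is a finite energy solution on $J$. As a weak limit of $\phi_n$ it does not bubble. By Proposition~\ref{prop:breakdown}(i), it extends to the finite endpoints of $J$. By weak continuity in time the extension has the same data there as $\Phi$, and uniqueness joins the pieces.
\end{proof}

\section{Concentration compactness step}\label{sec:cc}

\subsection{Persistence of a profile}

We first show that the whole energy of a profile is present in $\phi_n$ at all times.

\begin{prop}\label{prop:persist}
In Proposition~\ref{prop:weak}, let $I_n=[0,T_n]$ with $T_n\to\infty$, or $I_n=[0,\infty)$. There are $R_n\to\infty$ such that $W_n=W[\phi_n,\Phi,R_n]$ has the following properties.
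\begin{enumerate}[label=(\alph*)]
\item Uniformly for $t\in I_n$, we have $\|W_n(t)\|_{L^2}^2\to2E[\Phi]$ and $\langle\partial\phi_n(t),W_n(t)\rangle\to2E[\Phi]$.
\item For every $\eta>0$ there is $K$ such that, for large $n$ and each $t\in I_n$, there is $V$ with
\[
 \|W_n(t)-V\|_{L^2}\le\eta,\qquad|V|\le K(1+t)^{-1/2}\one_{\{|r-t|\le K\}} .
\]
If $t\ge K$, we can take $V$ of the outgoing form $f(x)\,(1,-x/r)$ with $f$ valued in $\R^m$. If $t=T_n$, we can arrange $\|\nabla V\|_{L^2}\le K$.
\end{enumerate}
If $I_n=\R$, one sequence $R_n$ serves both time directions. For $t\le-K$ the function $V$ then has the incoming form $f(x)\,(1,x/r)$.
\end{prop}

\begin{proof}
Write $a_n$ and $\gamma_n$ for the quantities of Section~\ref{sec:transport} associated with $\phi_n$, and $a_\Phi$ and $q_\Phi$ for those associated with $\Phi$. By Proposition~\ref{prop:breakdown}, $\partial\Phi$ is confined and
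\begin{equation}\label{eq:out}
 \big\|\partial\Phi(t)-\tfrac12r^{-1/2}a_\Phi\,(1,-\omega)\big\|_{L^2}\to0\qquad\text{as }t\to\infty .
\end{equation}

\emph{Step 1: Choice of $R_n$.} Let $\rho_n\to\infty$ so slowly that $4\rho_n\in I_n$ and
\begin{equation}\label{eq:slow}
 \sup_{0\le t\le2\rho_n}\Big(\big|\langle\partial\phi_n-\partial\Phi,\partial\Phi\rangle\big|+\|\phi_n-\Phi\|_{L^2(B(0,4\rho_n))}\Big)\to0 .
\end{equation}
For each $K$, the function $t\mapsto\|q_\Phi(t)\|_{L^2(|u|\le K)}^2$ is integrable, by \eqref{eq:flux}. By Chebyshev's inequality and \eqref{eq:G}, we can choose $K_n\to\infty$ slowly and $R_n\in[\rho_n,2\rho_n]$ so that
\begin{equation}\label{eq:goodR}
 R_n\|q_\Phi(R_n)\|_{L^2(|u|\le K_n)}^2\to0,\qquad\|\partial_\omega\gamma_n(R_n)\|_{L^2}\le R_n^{1/4}.
\end{equation}
We may assume that these conditions exclude less than a third of $[\rho_n,2\rho_n]$. So they can be imposed in both time directions at once.

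For $t\le R_n$ we have $W_n=\partial\Phi$. In this range (a) follows from \eqref{eq:slow}. Part (b) follows from confinement and \eqref{eq:out} for large $t$, and from the continuity of $\partial\Phi$ in $L^2$ for bounded $t$.

\emph{Step 2: A test function.} Fix $\eta>0$, and write $R=R_n$. We claim that there are $K$ and functions $g_n(u,\omega)$, supported in $|u|\le K$, such that for large $n$
\begin{equation}\label{eq:g}
 \|a_\Phi(R)-g_n\|_{L^2_{u,\omega}}\le\eta,\qquad\|g_n\|_{L^\infty}+\|\partial_ug_n\|_{L^2}\le K,\qquad\|\partial_\omega g_n\|_{L^2}=o(R^{1/2}).
\end{equation}
On any fixed shell, \eqref{eq:out} shows that $a_\Phi(R)$ differs by $o(1)$ in $L^2$ from $a'=2R^{1/2}\partial_u\Phi(R)$. Let $a_\theta'$ be the mollification of $a'$ in $u$ at scale $\theta$. By \eqref{eq:tight}, $a'-a_\theta'$ is small in $L^2$ when $\theta$ is small, uniformly in $n$. Moreover $\|\partial_ua_\theta'\|_{L^2}\lesssim\theta^{-1}$. By \eqref{eq:goodR},
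\[
 \|\partial_\omega a_\theta'\|_{L^2}\lesssim\theta^{-1}R\,\|q_\Phi(R)\|_{L^2(|u|\le K_n)}=o(R^{1/2}).
\]
Compose $a_\theta'$ with the nearest point projection onto a large ball in $\R^m$, and multiply by a cutoff in $u$. Since $\partial\Phi$ is confined, this gives \eqref{eq:g}.

As $a_\Phi$ is tangent to $N$ at $\Phi$, we have at time $R$
\[
 |g_n-\Pi_{\gamma_n}g_n|\le|g_n-a_\Phi|+CK|\gamma_n-\Phi| .
\]
On the shell, $\|\gamma_n-\phi_n\|_{L^2_{u,\omega}}\lesssim_KR^{-1/2}$ by the energy bound. With \eqref{eq:slow} we obtain
\begin{equation}\label{eq:proj}
 \|g_n-\Pi_{\gamma_n(R)}g_n\|_{L^2}\le\eta+o(1).
\end{equation}

\emph{Step 3: Later times.} For $t\ge R$ put $V(t)=\frac12r^{-1/2}\big(\cT(t,R)g_n\big)(1,-\omega)$. By \eqref{eq:W}, \eqref{eq:out} and \eqref{eq:g},
\[
 \|W_n(t)-V(t)\|_{L^2}\le\eta+o(1)
\]
uniformly in $t$. This gives the first two claims in (b). For the third, replace $\cT(T_n,R)$ by $Y^\flat$ from \eqref{eq:flat} and use \eqref{eq:g}.

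Parallel transport is an isometry, so $\|V(t)\|_{L^2}=\|V(R)\|_{L^2}$. By \eqref{eq:proj}, $\|V(R)-\partial\Phi(R)\|_{L^2}\lesssim\eta+o(1)$. Finally, Proposition~\ref{prop:transport} and \eqref{eq:g} give, uniformly in $t$,
\[
 \langle\partial\phi_n(t),V(t)\rangle=\frac12\iint a_n(t)\cdot\cT(t,R)g_n\,du\,d\omega=\langle\partial\phi_n(R),V(R)\rangle+o(1).
\]
By \eqref{eq:slow}, the right side is $2E[\Phi]+O(\eta)+o(1)$. Since $\eta$ is arbitrary, (a) follows.
\end{proof}

\subsection{Orthogonality}

Let $\phi_n$ be as in Theorem~\ref{thm:profile}. Given a core, Propositions~\ref{prop:weak} and~\ref{prop:breakdown} yield, along a subsequence, a global solution $\Phi$ scattering in both directions. We call it the \emph{profile} of the core. Proposition~\ref{prop:persist} yields a transported profile, which we express in the original variables.

\begin{lem}\label{lem:orth}
Let $(t_n,x_n,\lambda_n)$ and $(t_n',x_n',\lambda_n')$ be orthogonal cores with transported profiles $W_n$ and $W_n'$. Then
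\[
 \sup_t|\langle W_n(t),W_n'(t)\rangle|\to0,\qquad\lambda_n'W_n(t_n',x_n'+\lambda_n'\cdot)\rightharpoonup0 .
\]
\end{lem}

\begin{proof}
Fix times $s_n$. By Proposition~\ref{prop:persist}(b), up to errors of size $\eta$ we may replace $W_n(s_n)$ and $W_n'(s_n)$ by functions $V$ and $V'$ with
\[
 |V|\lesssim_K|A|^{-1/2}\one_A,\qquad|V'|\lesssim_K|A'|^{-1/2}\one_{A'} .
\]
Here $A$ is the annulus with center $x_n$, radius $\rho=|s_n-t_n|$ and half-width $K\lambda_n$, and $A'$ is defined likewise. The inner product tends to zero unless $|A\cap A'|\gtrsim(|A||A'|)^{1/2}$ along a subsequence. Assume the latter, so that $|A|\approx|A'|\approx|A\cap A'|$.

Say $\lambda_n\le\lambda_n'$. Cover $A'$ by $O(|A'|/\lambda_n'^2)$ discs of radius $\lambda_n'$. Each meets $A$ in area $O(\lambda_n\lambda_n')$. Hence $\lambda_n\approx\lambda_n'$. We normalize $\lambda_n=1$, and then $1+\rho\approx1+\rho'$. If $\rho$ were bounded along a subsequence, the cores would not be orthogonal. So $\rho\to\infty$.

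With $D=x_n-x_n'$, we have $|D+\rho\omega|=\rho'+O(1)$ for a set of $\omega$ of measure $\gtrsim1$. Squaring shows that $D\cdot\omega$ lies in an interval of length $O(1)$ on this set. Therefore $|D|\lesssim1$, and then $\rho-\rho'=O(1)$. By orthogonality, $s_n-t_n$ and $s_n-t_n'$ have opposite signs. Thus one of $V,V'$ is outgoing and the other incoming, about centers at bounded distance. Since $(1,-\omega)\cdot(1,\omega)=0$, again $\langle V,V'\rangle\to0$.

For the second claim, take $s_n=t_n'$ and let $V'$ be a rescaled test function. Then $\rho'=0$, so the last case does not occur.
\end{proof}

\subsection{Extraction of the profiles}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Suppose that $J\ge0$ cores have been chosen along a subsequence. Let $\sigma_J$ be the supremum of the energies of all profiles that arise, along further subsequences, from cores orthogonal to these $J$ cores. If $\sigma_J=0$, put $J^*=J$ and stop. Otherwise choose the next core so that its profile has energy at least $\sigma_J/2$. Passing to a diagonal subsequence, we obtain (i).

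By Proposition~\ref{prop:persist}(a) and Lemma~\ref{lem:orth}, uniformly in $t$,
\[
 \|w_n^J\|_{L^2}^2=\|\partial\phi_n\|_{L^2}^2-2\sum_{j\le J}\langle\partial\phi_n,W_n^j\rangle+\sum_{j,l\le J}\langle W_n^j,W_n^l\rangle
 =2E[\phi_n]-2\sum_{j\le J}E[\Phi^j]+o(1).
\]
This is (ii). It shows that $\sum_jE[\Phi^j]<\infty$, and hence
\begin{equation}\label{eq:sigma}
 \sigma_J\to0\qquad\text{as }J\to J^* .
\end{equation}

For (iii), take any core $(t_n,x_n,2^{-k_n})$, and consider a weak limit of the rescaled remainders $2^{-k_n}w_n^J(t_n,x_n+2^{-k_n}\cdot)$. Along a subsequence, one of two cases occurs.

In the first case the core is orthogonal to the first $J$ cores. By Lemma~\ref{lem:orth} the limit is $\partial\Phi(0)$, where $\Phi$ is a profile of energy at most $\sigma_J$.

In the second case its parameters relative to exactly one core $j\le J$ converge, and it is orthogonal to the others. Then $\partial\phi_n-W_n^j$ tends weakly to zero after rescaling, by (i). The other $W_n^l$ do so by Lemma~\ref{lem:orth}.

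In both cases $\limsup_n2^{-k_n}|P_{k_n}w_n^J(t_n,x_n)|\lesssim\sigma_J^{1/2}$. With \eqref{eq:sigma} this proves (iii).
\end{proof}

\section{The threshold theorem}\label{sec:threshold}

\subsection{Exclusion of bubbles}

Fix $E$ and $\delta$. In this subsection we assume $\delta\le E_*<\infty$. For a parameter $M_0$, put
\[
 \mathfrak m[\phi](t)=\sup_{k\in\Z,\,x\in\R^2}\ \frac12\int_{B(x,2^{M_0-k})}\big|P_{[k-M_0,k+M_0]}\partial\phi(t)\big|^2 .
\]
This is continuous in $t$.

\begin{lem}\label{lem:M0}
There is $M_0=M_0(E,\delta)$ such that no sequence of classical solutions with energy at most $E$ and $\sup_t\mathfrak m\le E_*-\delta/2$ bubbles.
\end{lem}

\begin{proof}
We first show that for large $M_0$, every soliton of energy at most $E$ has $\mathfrak m>E_*-\delta/2$. Otherwise take a sequence of counterexamples with $M_0\to\infty$. Their Lorentz factors are at most $E/E_*$. Translate and rescale dyadically, so that the gradient of each underlying harmonic map attains its maximum at the origin, with a value in $[1,2]$. By elliptic regularity a subsequence converges locally smoothly to a soliton. This soliton has energy at least $E_*$, which contradicts weak lower semicontinuity.

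If a sequence bubbles, we may take the scales to be dyadic. By weak equicontinuity, the rescaled derivatives converge weakly at each time. The operator $f\mapsto\one_BP_{[k-M_0,k+M_0]}f$ is compact on $L^2$ for every disc $B$. So $\mathfrak m$ exceeds $E_*-\delta/2$ at some time along the sequence.
\end{proof}

\begin{prop}\label{prop:nobubble}
If $M$ is large enough, then every classical solution with $E[\phi]\le E$ and $\cF_M(\phi[0])\le E_*-\delta$ satisfies $\mathfrak m[\phi]<E_*-\delta/2$ throughout its lifespan.
\end{prop}

\begin{proof}
Suppose not, and take counterexamples $\phi_n$ with $M_n\to\infty$. Consider the time closest to $0$ at which $\mathfrak m[\phi_n]\ge E_*-\delta/2$. Translate, rescale dyadically and, if necessary, reflect time. We may then assume that this time is $0$, that the data are prescribed at a time $T_n\ge0$, and that
\begin{equation}\label{eq:first}
 \liminf_n\frac12\int_{B(0,2^{M_0})}\big|P_{[-M_0,M_0]}\partial\phi_n(0)\big|^2\ge E_*-\frac\delta2 .
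\end{equation}
By Lemma~\ref{lem:M0}, the restrictions of $\phi_n$ to $[0,T_n]$ do not bubble. Along a subsequence, $T_n\to T\in[0,\infty]$.

We claim that there are $E'\ge E_*-\delta/2$ and $W_n\in L^2$ with
\begin{equation}\label{eq:pair}
 \|W_n\|_{L^2}^2\to2E',\qquad\langle\partial\phi_n(T_n),W_n\rangle\to2E' .
\end{equation}
Moreover, for each $\eta>0$ there are $K$ and $V_n$ such that for large $n$
\begin{equation}\label{eq:Vn}
 \|W_n-V_n\|_{L^2}\le\eta,\qquad|V_n|\le K(1+T_n)^{-1/2}\one_{\{|r-T_n|\le K\}},\qquad\|\nabla V_n\|_{L^2}\le K .
\end{equation}
If $T>0$, let $\Phi$ be the limit from Proposition~\ref{prop:weak} and put $E'=E[\Phi]$. Then $E'\ge E_*-\delta/2$ by \eqref{eq:first}. For $T=\infty$ the claim is Proposition~\ref{prop:persist} at $t=T_n$. For $0<T<\infty$ take $W_n=\partial\Phi(T)$, and let $V_n$ be a fixed test function close to it. For $T=0$ take $W_n$ to be the weak limit of $\partial\phi_n(T_n)$, which is also the weak limit of $\partial\phi_n(0)$.

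Put
\[
 f_n=P_{[-M_n,M_n]}\partial\phi_n(T_n),\qquad A_n=\{|r-T_n|\le2^{M_n}\},\qquad\kappa_n^2=8^{M_n}/|A_n| .
\]
By the gradient bound in \eqref{eq:Vn}, the part of $V_n$ at frequencies above $2^{M_n}$ tends to zero in $L^2$. The part at frequencies below $2^{-M_n}$ is $O_K(2^{-M_n/2})$ in $L^2$, by Schur's test and the support of $V_n$. Hence
\[
 \langle\partial\phi_n(T_n),V_n\rangle=\langle f_n,V_n\rangle+o(1).
\]
Since $|A_n|\lesssim4^{M_n}(1+T_n)$, we have $\|V_n\|_{L^\infty}\lesssim K2^{-M_n/2}\kappa_n$. Therefore
\[
 \int_{\{|f_n|>\kappa_n\}}|f_n||V_n|\le\kappa_n^{-1}\|V_n\|_{L^\infty}\|f_n\|_{L^2}^2\to0 .
\]
For large $n$, $V_n$ is supported in $A_n$. On the rest of $A_n$ we use the Cauchy--Schwarz inequality and the hypothesis on $\cF_{M_n}$. With \eqref{eq:pair} this gives
\[
 2E'\le\big(2(E_*-\delta)\big)^{1/2}(2E')^{1/2}+O(\eta).
\]
Letting $\eta\to0$ yields $E'\le E_*-\delta$, a contradiction.
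\end{proof}

\subsection{The a priori bound}

We need a version of (C) on short time intervals, where only high frequencies are assumed to be dispersed.

\begin{lem}\label{lem:short}
There is $\eps=\eps(E)\in(0,\epsilon(E)]$ with the following property. Let $\phi$ be classical, of energy at most $E$, on an interval $J$ of finite length $\theta$. If $\|P_k\phi\|_{L^\infty(J\times\R^2)}\le\eps$ for all $k$ with $2^k\theta>\eps$, then $\|\phi\|_{Z[J]}\lesssim1$.
\end{lem}

\begin{proof}
By scaling we may assume $\frac12\le\theta\le1$. The range $|h|>1$ contributes $O(1)$ to the $Z$ norm, since $\|\phi(\cdot+h)-\phi\|_{L^8_x}^8\lesssim|h|^2E$.

For $|h|\le1$, split the $x$-integral over the discs $B(x_0,1)$ with $x_0\in\Z^2$. Let $\vartheta(x_0)$ be the energy on $B(x_0,8)$ at the start of $J$. If $\vartheta(x_0)\le\eps_0$, then cutting off and (A) bound the contribution of $x_0$ by $O(\vartheta(x_0)^4)$. These terms sum to $O(1)$. Only $O(1)$ points $x_0$ remain.

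So it suffices to show the following when $\eps$ is small: on $J\times B(x_0,2)$, the map $\phi$ coincides with a solution $\psi$ of energy at most $E+1$ such that $\ED[\psi;J]\le\epsilon(E+1)$. Then (C) applies to $\psi$.

Take $x_0=0$, and consider any sequence $\phi_n$ satisfying the hypothesis with $\eps=\eps_n\to0$. By the pigeonhole principle there are $r_n\to\infty$ with $r_n^2\le\eps_n^{-1/2}$, such that the energy in $\{r_n<r<r_n^2\}$ at the start of $J$ tends to zero. Cut off the data outside $B(0,2r_n)$. The resulting solution $\psi_n$ equals $\phi_n$ on $J\times B(0,2r_n-1)$, and its energy outside $B(0,r_n+1)$ is $o(1)$. In particular it exists on $J$, and
\[
 \partial\psi_n-\partial\phi_n\to0\qquad\text{in }L^\infty_tL^2(r<r_n^2/2).
\]
Consider a weak limit of $\nabla\psi_n(t_n)$, rescaled by $\lambda_n$ about $x_n$. It vanishes if $\lambda_n/r_n\to\infty$ or $|x_n|/r_n\to\infty$. Otherwise it equals the corresponding limit for $\phi_n$. Every Littlewood--Paley piece of that limit vanishes, because $\lambda_n\eps_n\to0$. Hence $\ED[\psi_n;J]\to0$, as required.
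\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Choose $M$ as in Proposition~\ref{prop:nobubble}, or arbitrarily if $E_*=\infty$. By Lemma~\ref{lem:M0}, no sequence of solutions satisfying the hypotheses of the theorem bubbles. In particular no single such solution bubbles. By Proposition~\ref{prop:breakdown}, each is global and scatters in both directions.

Suppose that a sequence $\phi_n$ of such solutions has $\|\phi_n\|_{Z[\R]}\to\infty$. Apply Theorem~\ref{thm:profile}, and let $\eps$ be as in Lemma~\ref{lem:short}. By \eqref{eq:sigma}, we can choose $J$ with $\sigma_J\ll\eps^2$. Then there is $\Lambda$ such that, for large $n$,
\begin{equation}\label{eq:cover}
 \|P_k\phi_n(t)\|_{L^\infty}>\eps\quad\Longrightarrow\quad|t-t_n^j|\le\Lambda\lambda_n^j\ \text{ and }\ 2^k\lambda_n^j\le\Lambda\ \text{ for some }j\le J .
\end{equation}
Otherwise we would find a core, orthogonal to the first $J$ cores, whose profile has energy $\gtrsim\eps^2$.

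Cut each window $[t_n^j-\Lambda\lambda_n^j,\,t_n^j+\Lambda\lambda_n^j]$ into $O(\Lambda^2/\eps)$ pieces of length at most $\eps\lambda_n^j/\Lambda$. All the endpoints together divide $\R$ into a number of open intervals that is bounded independently of $n$.

If such an interval meets no window, then (C) applies on it by \eqref{eq:cover}. Otherwise its length $\theta$ is at most $\eps\lambda_n^j/\Lambda$ for every window $j$ that it meets. Then $2^k\theta>\eps$ implies $2^k\lambda_n^j>\Lambda$ for all those $j$, and Lemma~\ref{lem:short} applies by \eqref{eq:cover}. Summing over the intervals shows that $\|\phi_n\|_{Z[\R]}$ is bounded. This contradiction completes the proof.
\end{proof}

\end{document}
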